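\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\proofend}{\hspace*{\fill} $\Box$\par\bigskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gf}{\varphi}
\newcommand{\go}{\omega}
\newcommand{\pp}{\partial}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Closed characteristics near displaceable hypersurfaces]
{Closed characteristics near displaceable hypersurfaces via the coarea formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem stated by Frauenfelder and Schlenk for all symplectic manifolds says
that contractible closed characteristics exist on a dense set of hypersurfaces
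near a displaceable one. We show the following.
\begin{itemize}
\item
In every tame symplectic manifold, in particular in every closed one, the
theorem follows by calculus from the existence of holomorphic spheres in
$S^2\times M$. It holds for almost every nearby hypersurface.
\item
The same proof gives the sharp energy--capacity inequality for tame manifolds.
\item
With no hypothesis at infinity the theorem is false. We give an explicit
counterexample in dimension four.
\end{itemize}
The closed orbits are limits of level curves of the Hamiltonian on a
holomorphic curve. Displacement forces these level curves to close up, and the
coarea formula bounds their periods.
\end{abstract}

\maketitle

\section{Results}

\noindent
Let $(M,\go)$ be a connected symplectic manifold without boundary. Hamiltonian
vector fields are given by $\go(X_H,\cdot)=-dH$. For a compactly supported
smooth function $K\colon[0,1]\times M\to\RR$ we write $\gf_K^t$ for the flow,
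$\gf_K=\gf_K^1$, and
\[
\|K\|=\int_0^1\bigl(\max K_t-\min K_t\bigr)\,dt .
\]
A set $A\subset M$ is {\it displaceable} if $\gf_K(A)\cap A=\emptyset$ for
some such $K$.

Hypersurfaces are compact, connected, orientable and without boundary.
A {\it thickening} of a hypersurface $S$ is a diffeomorphism
$\psi\colon S\times I\to U$ onto an open subset of $M$, where $I\subset\RR$ is
an open set containing $0$ and $\psi(x,0)=x$. It is called displaceable if $U$
is. Put $S_\eps=\psi(S\times\{\eps\})$. The {\it closed characteristics} of
$S_\eps$ are the closed integral curves of the line field
$\ker(\go|_{S_\eps})$, and $\cp^\circ(S_\eps)$ is the set of those which are
contractible in $M$. As in the proof given in \cite{FS}, which yields a
contractible orbit of unspecified multiplicity, they may be traversed several
times.

We call $(M,\go)$ {\it tame}, or geometrically bounded, if it has an
$\go$-compatible almost complex structure $J_0$ whose metric
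$\go(\cdot,J_0\cdot)$ is bi-Lipschitz to a complete metric with sectional
curvature bounded above and injectivity radius bounded away from zero.
Examples are closed manifolds, completions of compact manifolds with convex
boundary, twisted cotangent bundles of closed manifolds \cite{CGK}, and
products of these.

\begin{theorem}\label{t:main}
Let $\psi\colon S\times I\to U$ be a displaceable thickening of a hypersurface
in a tame symplectic manifold. Then the set
$\{\eps\in I\mid\cp^\circ(S_\eps)\neq\emptyset\}$ is dense in $I$, and its
complement in $I$ has measure zero.
\end{theorem}

The density statement is Theorem~1.1 of \cite{FS}, except that tameness is not
assumed there. {\it We do not prove that unrestricted statement, because it is
false}; see Theorem~\ref{t:ex}. Schlenk's later paper \cite{S} assumes tameness
and a semi-positivity condition. No condition of the second kind is needed
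here.

The proofs in \cite{FS,S} combine curve shortening in Hofer's metric with the
theorem of McDuff and Slimowitz \cite{MSl} on length minimizing paths. That
theorem uses quasi-cylinders and moduli spaces of Floer trajectories with a
circle action, and in general $S^1$-equivariant virtual cycles. A second route
goes through action selectors \cite{FGS}. It was carried out with spectral
invariants in Floer homology by Usher \cite{U} for closed manifolds and by
Sugimoto \cite{Su} for convex ones.

Our proof uses none of these tools. It quotes one fact about holomorphic
curves, Theorem~\ref{t:G}, which is the existence statement behind Gromov's
non-squeezing theorem and involves no dynamics. The rest is Fubini's theorem,
the coarea formula, the Arzel\`a--Ascoli theorem and Fatou's lemma. We now
state what the argument proves, and then the counterexample.

\bigskip\noindent
{\bf 1. A bound for the periods}

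\smallskip\noindent
Let $H\colon M\to[0,\infty[$ be smooth with compact support. The positive
regular values of $H$ form an open set of full measure. For such a value $c$
let $T_H(c)\in\;]0,\infty]$ be the infimum of the periods of those closed
orbits of $X_H$ on $H^{-1}(c)$ which are contractible in $M$. Near a compact
regular level, periods are bounded away from zero, and a limit of contractible
orbits of bounded period is a contractible orbit. Hence $T_H$ is lower
semicontinuous, and so measurable.

\begin{theorem}\label{t:int}
If $(M,\go)$ is tame and $\gf_K(\supp H)\cap\supp H=\emptyset$, then
\[
\int_0^{\max H}T_H(c)\,dc\;\le\;\|K\| .
\]
\end{theorem}

\begin{corollary}\label{c:ec}
If in addition $X_H$ has no non-constant contractible closed orbit of period
at most $1$, then $\max H\le\|K\|$.
\end{corollary}

In other words, the $\pi_1$-sensitive Hofer--Zehnder capacity of a subset of a
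tame manifold is at most its displacement energy. This is the main result of
\cite{U} for closed manifolds and of \cite{Su} for convex ones. The tame case
was left open in \cite{U}.

\bigskip\noindent
{\bf 2. The hypothesis at infinity cannot be dropped}

\begin{theorem}\label{t:ex}
There is an exact symplectic $4$-manifold $M$ which contains
\begin{itemize}
\item[(i)]
a displaceable Lagrangian torus $L$ with $\pi_1(L)\to\pi_1(M)$ injective;
\item[(ii)]
a hypersurface of contact type with a displaceable thickening such that
$\cp^\circ(S_\eps)=\emptyset$ for all $\eps\in I$.
\end{itemize}
\end{theorem}

So Theorem~1.1, the first assertion of Corollary~1.2, and Corollary~1.4 of
\cite{FS} fail for arbitrary symplectic manifolds. For tame manifolds the
applications in \cite{FS} follow from Theorem~\ref{t:main} as explained there,
and the application to magnetic flows needs no change. The example also
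conflicts with the non-compact case of a statement in \cite{LM}; see the
remark at the end. Displaceable exact Lagrangian submanifolds of non-tame
manifolds were constructed earlier by Muller \cite{Mul}, Murphy \cite{Mur} and
Dimitroglou Rizell \cite{DR}. What we need in addition is the injectivity
in~(i).

\bigskip\noindent
{\bf Sources of the ideas.}
The closest earlier work is that of Fish and Hofer \cite{FH}. They stretch the
almost complex structure along a whole interval of energy levels, and use
their theory of feral curves to show that holomorphic curves of bounded area
and genus which cross all these levels force closed orbits on almost every
level. The stretching in Step~1 is their idea, and Steps~4 and~5 are a direct
proof of a quantitative form of their principle. Encoding a Hamiltonian in a
symplectic form on $S^2\times M$, as in Step~2, is a standard device going back
to Gromov \cite{G}; see \cite{MS}. The link with displacement is Step~3, a
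length--area argument of Courant--Lebesgue type.

\section{Proofs}

\noindent
We begin with the result that we quote.

\begin{theorem}\label{t:G}
Let $(M,\go,J_0)$ be tame, and let $\sigma$ be an area form on the Riemann
sphere $(S^2,i)$. Let $\Omega_\tau$, $\tau\in[0,1]$, be a smooth path of
symplectic forms on $S^2\times M$ which starts at $\sigma\oplus\go$ and equals
$\sigma\oplus\go$ outside a fixed compact set. Let $\widehat J$ be an
$\Omega_1$-compatible almost complex structure which equals $i\oplus J_0$
outside a compact set. Then every point of $S^2\times M$ lies on a finite
connected tree of $\widehat J$-holomorphic spheres of total class
$[S^2\times\mathrm{pt}]$.
\end{theorem}

This is the deformation invariance of a single Gromov--Witten invariant. For
$i\oplus J_0$ the only curves in this class are the spheres $S^2\times\{x\}$.
They are regular, so the invariant counting curves through a point equals~$1$.
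Its invariance is classical for closed semi-positive manifolds \cite{G,MS}. For
all closed manifolds it is proved with virtual cycles in \cite{FO,LT}, and for
all tame ones it is \cite[Theorem~1.1]{Lu}. Tameness enters our proof only
here.

\bigskip\noindent
{\it Proof of Theorem~\ref{t:int}:}
Fix $E>\|K\|$ and a non-empty compact set $C\subset\;]0,\max H[$ of regular
values of $H$. It suffices to show that $\int_C T_H(c)\,dc\le E$. Choose an
interval $[a,b]$ of regular values with $0<a<b<\min C$, and put
\[
N=H^{-1}\bigl([a,b]\cup C\bigr),\qquad X=X_H .
\]
Lengths and gradients in $M$ refer to the metric $\go(\cdot,J_0\cdot)$.

\step{Step 1. Stretching.}
On the neighbourhood $\{dH\neq0\}$ of the compact set $N$ let
$Y=\nabla H/|\nabla H|^2$ and $\alpha=\go(Y,\cdot)$. Then
$dH(Y)=\alpha(X)=1$ and $dH(X)=\alpha(Y)=0$. Since $X=J_0\nabla H$, the
$\go$-complement $\xi=\ker dH\cap\ker\alpha$ of the plane spanned by $X$ and
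$Y$ is $J_0$-invariant. For each integer $k\ge1$ define an $\go$-compatible
almost complex structure on $\{dH\neq0\}$ by
\[
J_kY=kX,\qquad J_kX=-\tfrac1kY,\qquad J_k|_\xi=J_0|_\xi .
\]
Writing $w=dH(w)\,Y+\alpha(w)\,X+w^\xi$ with $w^\xi\in\xi$, we find
\begin{equation}\label{e:J}
\go(w,J_kw)=k\,dH(w)^2+\tfrac1k\,\alpha(w)^2+|w^\xi|^2,
\qquad dH(J_kw)=-\tfrac1k\,\alpha(w).
\end{equation}

\step{Step 2. A curve of area at most $E$.}
Let $R=[-1,1]\times[0,1]$, with complex coordinate $z=s+it$, and let
$z_0=(0,\frac12)$. We claim that for each $k$ there are a space $\Sigma$,
consisting of $R$ and a possibly empty tree of spheres attached at $z_0$, and a
continuous map $v\colon\Sigma\to M$, smooth on $R$ and on each sphere, such that
\begin{itemize}
\item[(a)] $v^*\go\ge0$ and $\int_\Sigma v^*\go\le E$;
\item[(b)] $dv\circ i=J_k\circ dv$ at all points of $v^{-1}(N)$;
\item[(c)] $v(s,0)=\gf_K(v(s,1))$ for all $s\in[-1,1]$;
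\item[(d)] $H\circ v$ takes the value $\max H$ at $z_0$ or on the tree.
\end{itemize}

After adding a function of $t$ to $K$ if $M$ is closed, and reparametrizing
time, we may assume that $\min K_t\le0\le\max K_t$ and that $K_t=0$ for $t$
near $0$ and $1$. This changes neither $\gf_K$ nor $\|K\|$. Extend $K$
periodically in $t$, and view $S^2$ as the cylinder $\RR\times\RR/\ZZ$ with two
points added. Let $\beta\colon\RR\to[0,1]$ be smooth, compactly supported,
equal to $1$ on $[-2,2]$ and monotone on either side. The continuous function
$\max_x\beta'(s)K_t(x)$ on the cylinder is non-negative, compactly supported,
and has integral $\|K\|$. So there is an area form $\sigma$ on $S^2$ of total
area $E$ such that $\sigma(\pp_s,\pp_t)>\beta'(s)K_t(x)$ for all $s,t,x$. Put
\[
\Omega_\tau=\sigma\oplus\go-\tau\,d(\beta K\,dt),\qquad\tau\in[0,1].
\]
The $\Omega_\tau$-complement of a fibre $\{z\}\times M$ is spanned by $\pp_s$
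and $\pp_t+\tau\beta X_K$. On this pair $\Omega_\tau$ takes the value
$\sigma(\pp_s,\pp_t)-\tau\beta'K>0$, so $\Omega_\tau$ is symplectic. The map
\[
\Phi\colon R\times M\to S^2\times M,\qquad
\Phi(s,t,x)=\bigl(s,t,\gf_K^t(x)\bigr),
\]
satisfies $\Phi^*\Omega_1=\sigma\oplus\go$.

Since $\gf_K(N)\cap N=\emptyset$, the local diffeomorphism $\Phi$ is injective
on the compact set $R\times N$, and so extends to an embedding of a
neighbourhood of it. The compatible complex structures on a symplectic vector
space form a contractible space. Hence there is a smooth family $J^z$,
$z\in S^2$, of $\go$-compatible almost complex structures on $M$, equal to
$J_0$ outside a compact set, such that
\[
(\gf_K^t)^*J^{(s,t)}=J_k\quad\text{on $N$, for all $(s,t)\in R$.}
\]
Let $\widehat J$ be $J^z$ on the fibres and the lift of $i$ on their
$\Omega_1$-complements. Then $\widehat J$ is $\Omega_1$-compatible, the
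projection to $S^2$ is holomorphic, and $\Phi^*\widehat J=i\oplus J_k$ on
$R\times N$.

Choose $x_0$ with $H(x_0)=\max H$. Theorem~\ref{t:G} gives a tree of spheres
through $\Phi(z_0,x_0)$, and its $\Omega_1$-area is $E$. Its projection to
$S^2$ is holomorphic of degree one. So one sphere is a section
$z\mapsto(z,u(z))$ and the others lie in fibres. Define
$v(s,t)=(\gf_K^t)^{-1}(u(s,t))$ on $R$, and attach at $z_0$ the spheres in the
fibre over $z_0$, composed with $(\gf_K^{1/2})^{-1}$. Then (b) and (d) hold by
construction, and (c) holds because $u(s,0)=u(s,1)$. Everywhere on $\Sigma$ the
map $v$ is holomorphic for an $\go$-compatible structure depending on $z$, so
$v^*\go\ge0$. The part of the tree we have used has area
$\int_R\sigma+\int_\Sigma v^*\go$, and the rest has non-negative area. This
gives (a).

\step{Step 3. Displacement closes the level curves.}
We claim that for all large $k$ there is a rectangle $R'\subset R$, with $z_0$
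in its interior, such that $H\circ v<b$ on $\pp R'$.

Fix a smooth function $\chi\colon\RR\to[0,1]$ with $\chi=0$ on $]-\infty,a]$
and $\chi=1$ on $[b,\infty[$, and let $f=\chi\circ H\circ v$ on $R$. Outside
$v^{-1}(N)$ we have $\nabla f=0$. On $v^{-1}(N)$, (b) and \eqref{e:J} give
\[
k\,|\nabla(H\circ v)|^2
= k\,dH(\pp_sv)^2+\tfrac1k\,\alpha(\pp_sv)^2
\le\go(\pp_sv,\pp_tv).
\]
By (a), $\int_R|\nabla f|^2\le\max|\chi'|^2\,E/k$. So for large $k$,
\[
\delta:=\int_R|\nabla f|\,ds\,dt<\tfrac13 .
\]
By Fubini's theorem, on each side of $z_0$ there is a vertical segment
$\{s\}\times[0,1]$ along which $f$ varies by at most $\delta$. Likewise, above
and below $z_0$ there are horizontal segments $[-1,1]\times\{t\}$ along which
$f$ varies by at most $2\delta$.

By (c), the points $v(s,0)$ and $v(s,1)$ cannot both lie in $\supp H$. Thus $f$
vanishes at one end of every vertical segment. Hence $f\le\delta$ on our two
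vertical segments, and $f\le3\delta<1$ on the two horizontal ones, which cross
them. These four segments enclose the required rectangle.

\step{Step 4. The coarea formula.}
Let $\Sigma'$ be $R'$ together with the tree at $z_0$, and let
$h=H\circ v|_{\Sigma'}$. The space $\Sigma'$ is connected, and $h$ attains
$\max H$ and is less than $\min C$ on $\pp R'$. So every $c\in C$ is a value of
$h$ which is not attained on $\pp R'$. Discard the critical values of $h$ on
$R'$ and on the spheres, and the values at the nodes; they form a null set. For
the remaining $c\in C$, the set $h^{-1}(c)$ is a non-empty finite union of
circles, each lying in a disc or a sphere.

Let $\nu\neq0$ be tangent to such a circle. By (b) and \eqref{e:J},
\[
\alpha(dv\,\nu)=-k\,dh(i\nu)\neq0 .
\]
We can therefore parametrize the circle so that its image under $v$ is a loop
\[
\gamma\colon\RR/T_\gamma\ZZ\to H^{-1}(c)
\quad\text{with}\quad\alpha(\dot\gamma)=1 .
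\]
This loop is contractible in $M$, and $\dot\gamma^{\,\xi}=\dot\gamma-X$. If
$\nu$ is the velocity of this parametrization, then \eqref{e:J} gives
\[
v^*\go(\nu,i\nu)=\tfrac1k+|\dot\gamma-X|^2,\qquad|dh(i\nu)|=\tfrac1k .
\]
So in the local coordinates formed by the level $c$ and the parameter $\theta$
of $\gamma$, the density $v^*\go$ equals
$(1+k|\dot\gamma-X|^2)\,d\theta\,dc$. Summing over the circles in $h^{-1}(c)$,
put
\[
\ca_k(c)=\sum_\gamma
\Bigl(T_\gamma+k\int_0^{T_\gamma}|\dot\gamma-X|^2\,d\theta\Bigr).
\]
Then (a) shows that for all large $k$,
\begin{equation}\label{e:co}
\int_C\ca_k(c)\,dc\le E .
\end{equation}

\step{Step 5. The limit.}
For almost every $c\in C$ the number $\ca_k(c)$ is defined for all large $k$.
Fix such a $c$. We claim that $T_H(c)\le\liminf_k\ca_k(c)$.

Suppose that $\ca_k(c)\le\Lambda$ for infinitely many $k$. For each of them
choose one loop $\gamma_k$ from Step~4, of period $T_k$. Then
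\[
T_k\le\Lambda,\qquad\int_0^{T_k}|\dot\gamma_k-X|^2\,d\theta\le\Lambda/k .
\]
We first show that $T_k$ stays away from zero. There is a constant $B$ such
that $|\int_\gamma\alpha|\le B\,\ell(\gamma)^2$ for every loop $\gamma$ in the
compact manifold $H^{-1}(c)$, where $\ell$ denotes length. For long loops this
is clear. A short loop lies in a chart, where we can subtract from $\alpha$ the
exact form with constant coefficients that agrees with it at one point of the
loop. With $\mu=\max|X|$, the Cauchy--Schwarz inequality gives
$\ell(\gamma_k)\le\mu T_k+(\Lambda T_k/k)^{1/2}$. Hence
\[
T_k=\int_{\gamma_k}\alpha\le2B\bigl(\mu^2T_k^2+\Lambda T_k/k\bigr),
\quad\text{that is,}\quad
1\le2B\bigl(\mu^2T_k+\Lambda/k\bigr).
\]
Along a subsequence, therefore, $T_k\to T\in\;]0,\Lambda]$.

The loops $y_k(\theta)=\gamma_k(T_k\theta)$, $\theta\in\RR/\ZZ$, satisfy
$\|\dot y_k-T_kX(y_k)\|_{L^2}^2\le\Lambda^2/k$. By the Arzel\`a--Ascoli theorem
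a subsequence converges uniformly to a loop $y$ in $H^{-1}(c)$, and passing to
the limit in the integrated equation gives $\dot y=T\,X(y)$. As a uniform limit
of contractible loops, $y$ is contractible. So $T_H(c)\le\Lambda$, which proves
the claim.

Fatou's lemma and \eqref{e:co} now give $\int_CT_H(c)\,dc\le E$.
\proofend

\noindent
{\it Proof of Theorem~\ref{t:main}:}
Let $G=\{\eps\in I\mid\cp^\circ(S_\eps)\neq\emptyset\}$, and let
$[\eps_0-\delta,\eps_0+\delta]$ be any interval in $I$. Define
\[
H=\exp\Bigl(-\frac1{\delta^2-(\eps-\eps_0)^2}\Bigr)
\quad\text{on $S_\eps$ for }|\eps-\eps_0|<\delta,
\]
and $H=0$ elsewhere. The support of $H$ lies in $U$, so by Theorem~\ref{t:int}
$T_H(c)$ is finite for almost every $c\in\;]0,\max H[$. The corresponding
levels of $H$ are the sets $S_{\eps_0-r}\cup S_{\eps_0+r}$ with $0<r<\delta$,
and closed orbits on them are closed characteristics. So for almost every
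$r\in\;]0,\delta[$, one of $\eps_0\pm r$ lies in $G$. In particular, $G$ is
dense.

Moreover, $G$ is measurable by the semicontinuity noted before
Theorem~\ref{t:int}, and we have shown that it fills at least half of every
compact interval in $I$. By Lebesgue's density theorem, $I\setminus G$ is a
null set.
\proofend

\noindent
{\it Proof of Corollary~\ref{c:ec}:}
Here $T_H\ge1$, so the claim follows from Theorem~\ref{t:int}.
\proofend

\noindent
{\it Proof of Theorem~\ref{t:ex}:}
We move the zero section of $T^*T^2$ through graphs of exact forms, and glue
neighbourhoods of these graphs to each other, omitting some identifications.

\step{The graphs.}
Let $T^2=(\RR/2\pi\ZZ)^2$ and $T^*T^2=T^2\times\RR^2$, with coordinates $(q,p)$
and symplectic form $dp\wedge dq$. For $t\in[0,3]$ let
$\lambda_t=\lambda_t^1\,dq_1+\lambda_t^2\,dq_2$, where
\begin{align*}
\lambda_t^1&=t\,(2\cos q_1-\cos2q_1)+6\cos(\pi t)\cos q_1,\\
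\lambda_t^2&=t\cos q_2+t^2\sin q_2 .
\end{align*}
Then $\lambda_t=dg_t$ for a smooth family of functions $g_t$ on $T^2$. Consider
the closed set
\[
D=\bigl\{(q,t,t')\in T^2\times[0,3]^2\;\big|\;
\cos q_1\ge0\text{ and }|t-t'|\ge2\bigr\},
\]
and let $\pp D$ be its frontier in $T^2\times[0,3]^2$. With $c=\cos q_1$ we
have $2\cos q_1-\cos2q_1=1+2c(1-c)$. We need three facts.
\begin{itemize}
\item[(A)]
On $\pp D$ we have $|\lambda_t(q)-\lambda_{t'}(q)|\ge2$. Indeed, there either
$c\ge0$ and $|t-t'|=2$, or $c=0$ and $|t-t'|\ge2$. In both cases
$|\lambda_t^1-\lambda_{t'}^1|=|t-t'|\,\bigl(1+2c(1-c)\bigr)\ge2$.
\item[(B)]
If $c\le0$, then $\lambda_3^1-\lambda_0^1=3-6c(1+c)\ge3$.
\item[(C)]
For fixed $q$ the path $t\mapsto\lambda_t(q)$ takes no value three times,
because $\lambda_t^2$ is a non-constant polynomial in $t$ of degree at most two.
\end{itemize}

\step{The manifold.}
For $0<r<1$ let $V_t=\{(q,p)\mid|p-\lambda_t(q)|<r\}$. In the disjoint union of
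the sets $V_t$, $t\in[0,3]$, identify $(q,p)\in V_t$ with the same point of
$V_{t'}$ whenever $(q,t,t')\notin D$.

This relation is reflexive and symmetric. We claim that it is transitive if $r$
is small. Otherwise, for a sequence $r\to0$ there are $q,t,t',t''$ with
\begin{equation}\label{e:tr}
(q,t,t')\notin D,\qquad(q,t',t'')\notin D,\qquad(q,t,t'')\in D,
\end{equation}
such that $\lambda_t(q)$, $\lambda_{t'}(q)$ and $\lambda_{t''}(q)$ are within
$2r$ of each other. At a limit point of these quadruples the three values
coincide. There \eqref{e:tr} still holds, because $D$ is closed and, by (A),
none of the three triples lies in $\pp D$. But \eqref{e:tr} forces $t,t',t''$
to be pairwise distinct, which contradicts (C).

Fix such an $r$, and let $M$ be the quotient. If $(q,p)\in V_t\cap V_{t'}$,
then $(q,t,t')\notin\pp D$ by (A). So the set along which $V_t$ and $V_{t'}$
are glued is both open and closed in $V_t\cap V_{t'}$. It follows that $M$ is a
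Hausdorff manifold with charts $V_t$. For $|t-t'|<2$ the gluing is along all of
$V_t\cap V_{t'}$, so $M$ is connected and is covered by the charts with
rational $t$. The natural map $M\to T^*T^2$ is a local diffeomorphism, and we
use it to pull back the exact form $dp\wedge dq$ and the projection $q$ to
$T^2$.

The charts $V_0$ and $V_3$ are disjoint in $M$. Indeed, where $\cos q_1\ge0$
they are not glued, and where $\cos q_1<0$ they do not overlap, by (B).

\step{The displacement.}
The function $-\pp_tg_t(q)$ is a time-dependent Hamiltonian on $M$. For
$|y|\le r/2$ the path $t\mapsto(q,\lambda_t(q)+y)\in V_t$, $t\in[0,3]$, is
smooth in $M$ and is a trajectory of this Hamiltonian. These trajectories fill
a compact set. Cutting off outside a neighbourhood of this set and rescaling
time, we get a compactly supported Hamiltonian whose time-one map sends
\[
W=\{(q,p)\in V_0\mid|p-\lambda_0(q)|\le r/2\}
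\]
into $V_3$. So $W$ is displaceable.

The graph $L\subset W$ of $\lambda_0$ is a Lagrangian torus and a section of
$q\colon M\to T^2$. This proves (i). In the symplectic coordinates
$(q,y)=(q,p-\lambda_0(q))$ on $W$, let $S_\eps=\{|y|=r/4+\eps\}$ for
$|\eps|<r/4$. These hypersurfaces are of contact type and form a displaceable
thickening. Their characteristics project under $q\colon M\to T^2$ to
non-constant straight lines. So no closed characteristic, however often
traversed, is contractible in $M$. This proves (ii).
\proofend

\noindent
{\bf Remark.}
In the covering of this manifold $M$ induced by $\RR^2\to T^2$, the set $W$
lifts to $\RR^2\times\{|y|\le r/2\}$. This lift contains symplectic balls of
every size, and each is displaced by a cut-off of the bounded Hamiltonian
$-\pp_tg_t$. The example is therefore also incompatible with the inequality
between Gromov width and displacement energy in \cite[Theorem~1.1]{LM}, in so
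far as that is stated for all non-compact manifolds. We have not identified the
step of the proof in \cite{LM} which is responsible. No conflict arises for
tame manifolds, and the proofs of Theorems~\ref{t:main} and~\ref{t:int} use
neither \cite{LM} nor the example.

\end{document}
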